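# Landau's Theory for a Two Dimensional Fermi Liquid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive Landau's theory of Fermi liquids from a lattice Hamiltonian, at fixed small coupling and down to temperature zero. The models are two dimensional, with an asymmetric, strictly convex Fermi curve that is held fixed by a counterterm. We prove Luttinger's theorem and Landau's formula for the long wave response of local observables. In real time, the linear density response of a ground state converges to the solution of Landau's kinetic equation. For repulsive forces it contains an undamped zero sound mode.

**Contents.** §I Introduction. §II Reduction to a Ladder Estimate. §III Ladders. §IV External Fields. §V Conservation Laws and Real Time. §A Bounds on Propagators. §B Sector Counting. References. Notation.

## I. Introduction

This paper concerns the response of an interacting Fermi gas to slowly varying external fields. Landau [L] predicted that, at low temperature, the gas responds like a collisionless gas of quasiparticles living on the Fermi curve $F$. They have a velocity $\mathbf v(\mathbf k)$ and interact through a kernel $f(\mathbf k,\mathbf k')$. In a weak potential $U$, their distribution should obey
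$$\partial_t\mathsf n+\mathbf v\cdot\nabla_{\mathbf x}(\mathsf n+f\mathsf n+U)=0.\tag{I.1}$$
The theory also predicts an undamped mode of (I.1), zero sound, and that the density is given by the area inside $F$ [Lu].

The microscopic source of (I.1) is the particle–hole ladder. Feldman, Knörrer and Trubowitz bounded the sum of these ladders and showed that it has limits along the two axes of transfer momentum [FKTl, Theorems I.20, I.22]. They used the bound to construct a liquid whose momentum distribution jumps at $F$ [FKTf]. We show that liquids of this kind obey Landau's theory.

### Bubbles in Momentum Space

Let $T=1/\beta$ be the temperature, $k_0\in\pi T(2\mathbb Z+1)$ and $q_0\in2\pi T\mathbb Z$. For real $\omega$ set
$$\Omega=\frac{\omega}{\omega-iq_0}\ \text{ if }q_0\ne0,\qquad\Omega=1\ \text{ if }q_0=0.$$
All of the singular behaviour in this paper comes from the following computation.

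**Lemma I.1.** *Let $\theta\in C_0^\infty(\mathbb R^2)$ equal one near the origin, and put $\theta_\Lambda=\theta(\cdot/\Lambda)$. Then*
$$I=-T\sum_{k_0}\int dE\ \frac{\theta_\Lambda(E,k_0)\,\theta_\Lambda(E+\omega,k_0+q_0)}{(E-ik_0)(E+\omega-ik_0-iq_0)}$$
*is uniformly bounded. There is a constant $\alpha$, depending only on $\theta$, such that*
$$I=\Omega-\alpha+O\big((|\omega|+|q_0|+T)/\Lambda\big).$$

**Proof.** If $|\omega|+|q_0|+T$ is at least a fixed small multiple of $\Lambda$, one of the two denominators is of order $\Lambda$ and the other is integrable. So $I=O(1)$.

In the opposite case, first drop the cutoffs. By residues, the $E$ integral vanishes unless $k_0$ and $k_0+q_0$ have opposite signs. There are $|q_0|/2\pi T$ such terms, and they add up to $\Omega-1$. The correction has numerator $1-\theta_\Lambda\theta_\Lambda$. Its $E$ integral vanishes for $|k_0|\gg\Lambda$, and is a smooth function of $(k_0,\omega,q_0)$ with gradient $O(\Lambda^{-2})$. Set $\omega=q_0=0$ in it and replace the sum by an integral. The result is independent of $\Lambda$. ∎

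### The Model

Let $e$ be a real analytic function on $\mathbb R^2/2\pi\mathbb Z^2$ such that

- **(H1)** its zero set $F$ is a single closed curve on which $\nabla e$ and the curvature never vanish, and $e<0$ inside $F$;
- **(H2)** $F$ has no centre of symmetry;
- **(H3)** $F$ fits in an open square with sides of length $2\pi/3$ parallel to the axes.

An example is $e=-2\cos k_1-2\cos k_2+\frac1{10}\sin^3k_1-\mu$, with $\mu$ slightly above $-4$. Hypothesis (H2) suppresses Cooper pairing, as in [FKTf]. Hypothesis (H3) excludes umklapp processes with at most six legs.

Let $V$ be real, even and of finite range, and let $n_{\mathbf x}=n_{\mathbf x\uparrow}+n_{\mathbf x\downarrow}$. On $(\mathbb Z/L\mathbb Z)^2$ consider
$$H=\sum_{\mathbf k,\sigma}\big(e(\mathbf k)+\delta e(\mathbf k)\big)a^*_{\mathbf k\sigma}a_{\mathbf k\sigma}+\frac g2\sum_{\mathbf x,\mathbf y}V(\mathbf x-\mathbf y):\!n_{\mathbf x}n_{\mathbf y}\!:.$$
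The counterterm $\delta e$ will make $F$ the Fermi curve of the interacting system.

An *observable* is a sum of normal ordered monomials of bounded degree that conserve the number of particles of each spin. Its coefficients must be summable against $(1+R)^{1/2}$, where $R$ is the radius of the monomial about the origin. In the Gibbs state, define
$$S(k)=\int_0^\beta\! d\tau\,e^{ik_0\tau}\langle e^{\tau H}a_{\mathbf k\sigma}e^{-\tau H}a^*_{\mathbf k\sigma}\rangle,\qquad 
\Pi_{AB}(q)=\int_0^\beta\! d\tau\sum_{\mathbf x}e^{iq_0\tau-i\mathbf q\cdot\mathbf x}\langle e^{\tau H}A_{\mathbf x}e^{-\tau H};B\rangle .$$
Here $A_{\mathbf x}$ is a translate of $A$, and the semicolon denotes truncation. Without interaction, $S=1/z$ with $z(k)=e(\mathbf k)-ik_0$.

### Landau's Theory

Given a function $Z>0$ on $F$, set $\mathbf v=Z\nabla e$. Give $\mathcal F=F\times\{\uparrow,\downarrow\}$ the measure $d\nu=ds/((2\pi)^2|\mathbf v|)$, where $ds$ is arc length. Write $\langle a,b\rangle=\int ab\,d\nu$, and let kernels act by integration against $\nu$. Let $\Omega_q$ be multiplication by $\Omega$ with $\omega=\mathbf v\cdot\mathbf q$. Let $\angle(\mathbf k,\mathbf k')\in[0,\frac\pi2]$ be the angle between the tangents to $F$.**Theorem I.2.** *There are $g_0,\kappa>0$ such that the following holds for real $|g|\le g_0$, all small $T$ and all $L\ge L_0(T)$. There are a real counterterm $\delta e$, a real function $Z$ on $F$ and a real symmetric kernel $f$ on $\mathcal F$ with*
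$$\sum_{\mathbf x}(1+|\mathbf x|)^{1/2}|\delta\hat e(\mathbf x)|\le C|g|,\qquad|Z-1|\le Cg^2,\qquad|Z(\mathbf k)-Z(\mathbf k')|\le Cg^2(|\mathbf k-\mathbf k'|+T)^\kappa,$$
$$\big|f-g\hat V(\mathbf 0)+g\,\delta_{\sigma\sigma'}\hat V(\mathbf k-\mathbf k')\big|\le Cg^2\angle(\mathbf k,\mathbf k')^{-1/4}+C|g|T,$$
*and with the following properties. All constants are independent of $T$ and $L$.*

*a) (Quasiparticle pole) For small $|z|$, with $Z$ evaluated at the radial projection of $\mathbf k$ on $F$,*
$$S(k)^{-1}=e(\mathbf k)-ik_0/Z+O(|z|^{1+\kappa}).$$

*b) (Luttinger's theorem) $\langle n_{\mathbf x\sigma}\rangle=(2\pi)^{-2}\,\mathrm{area}\{e<0\}+O(T^\kappa)$.*

*c) (Response) To observables $A,B$ there correspond bounded functions $a,b$ on $\mathcal F$ and a bounded number $c_{AB}$ such that, for all small $q$,*
$$\Pi_{AB}(q)=c_{AB}+\big\langle a,\Omega_q(1+f\Omega_q)^{-1}b\big\rangle+O\big((|q|+T)^\kappa\big).$$

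*d) (Unit charge) If $A=n_{\mathbf 0\sigma}$, one may take $c_{AB}=c_{BA}=0$, and $a$ the indicator function of the spin $\sigma$.*

The case $q=0$ gives Landau's formulas for the compressibility, $\langle1,(1+f)^{-1}1\rangle$, and for the spin susceptibility. The next theorem concerns real time.

**Theorem I.3.** *Fix a real $g$ with $|g|\le g_0$. Along some sequence $T\to0$, $L\to\infty$, the data $\delta e,Z,f$ and the Gibbs states converge. The limit $\langle\cdot\rangle_\infty$ is a ground state of the limiting Hamiltonian, with density exactly $2(2\pi)^{-2}\mathrm{area}\{e<0\}$. Let*
$$\mathcal R(t,\mathbf q)=i\int_0^tdt'\sum_{\mathbf x}e^{-i\mathbf q\cdot\mathbf x}\big\langle[n_{\mathbf x}(t'),n_{\mathbf 0}]\big\rangle_\infty,\qquad\mathcal L_{\mathbf q}=(\mathbf v\cdot\mathbf q)(1+f).$$

*a) For each $\mathbf q\ne\mathbf 0$, locally uniformly in $t$,*
$$\lim_{\epsilon\to0}\mathcal R(t/\epsilon,\epsilon\mathbf q)=\big\langle1,(1-e^{-it\mathcal L_{\mathbf q}})(1+f)^{-1}1\big\rangle .$$

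*b) Let $|\mathbf q|=1$, and suppose that $\nabla e\cdot\mathbf q$ has a unique, nondegenerate maximum on $F$. If $g\hat V(\mathbf 0)>0$ and $g$ is small enough, this limit contains a term $e^{-ic_st}$ with nonzero amplitude. The difference $c_s-\max_F\mathbf v\cdot\mathbf q$ is positive and of order $g^2$.*

By Kubo's formula, $-\mathcal R$ is the linear density response to a potential $e^{i\mathbf q\cdot\mathbf x}$ switched on at time zero. The right side of (a) is $-\int\mathsf n\,d\nu$ for the corresponding solution of (I.1). The coupling stays fixed as $\epsilon\to0$. Both theorems are proven in §V.

### Earlier Work

The diagrammatic argument for Landau's theory is due to Landau and to Nozières and Luttinger [L, NL]. It assumes the convergence and regularity that have to be proven here. Luttinger's theorem was established to all orders of perturbation theory in [PFKT]. The nonperturbative argument of [O] assumes Fermi liquid behaviour. The constructions [DR, BGM] control the two–point function at temperatures above $e^{-c/|g|}$. Collective dynamics of a Fermi ball has been derived in a mean field limit [BNPSS]. We know of no earlier proof of parts (b)–(d) of Theorem I.2, or of Theorem I.3, at fixed coupling.

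Sections II and III give a short lattice version of the construction in [FKTf], and Theorem I.2a is essentially contained in that work. We need the estimates in a form that admits external fields. The sectors come from [FMRT], the norms that detect overlapping loops from [FKTf, FKTr], and the Wick ordered flow from [S]. The cancellation in Lemma III.2 is the one exploited in [FKTl]. The new analysis is in §IV and §V.

Like [FKTf], we prescribe the interacting Fermi curve. We do not invert the map $e\mapsto e+\delta e$, a problem recorded as open in [BGM, §1.4]. Nor do we prove that the ground state is unique.

## II. Reduction to a Ladder Estimate

We choose a large scale parameter $M$ and then a small number $u$. In §II and §III, $g$ is complex with $|g|<u$. Put $\bar u=u^{3/4}$.

Constants $c$ depend only on $e$. Constants $C$ may also depend on $V$, $M$ and the observables. The exponent $\kappa>0$ depends only on $e$ and may decrease from line to line. We write $\int dk=TL^{-2}\sum_k$. The bound $L_0(T)$ is so large that the explicit Riemann sums in $\mathbf k$ below may be replaced by integrals.

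### Scales and Sectors

Let $r=\sqrt M$ be an integer, and put
$$\mathfrak l_j=r^{-j},\qquad\varepsilon_j=\mathfrak l_j^{3/4},\qquad\gamma_j^2=\mathfrak l_jM^{-j}.$$
Fix a smooth $\varphi$ that equals one on $[0,\frac12]$ and vanishes on $[1,\infty)$. Set $\chi_t=\varphi(M^t|z|)$ for $t\ge1$, and $\chi_0=1$. Let $J$ be the least integer with $M^{-J}\le\pi T$. Then $\chi_J=0$.

**Definition II.1.** For $j\ge1$ let $\mathcal N_j=\{|z|\le2M^{-j}\}$. Use the polar angle about a point inside $F$. The *sectors* of scale $j$ are the parts of $\mathcal N_j$ over the arcs of length $6\pi\mathfrak l_j$ centred at the multiples of $2\pi\mathfrak l_j$. Let $\{\zeta_s\}$ be a subordinate partition of unity in the angle, whose $n$th derivatives are $O(\mathfrak l_j^{-n})$. At scale $0$ there is one sector, $\mathcal N_0$, consisting of all momenta.

A tuple $s$ of sectors, one for each leg of a kernel, is *admissible* if it is compatible with conservation of spatial momentum. We let $\phi(s)$ be $\mathfrak l_j$ plus the largest angle $\angle$ between the centres of its sectors.

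Every sector lies in a sector of the preceding scale. We fix one and call it the parent. For $t\in[j,j+1]$, sectors and norms are those of scale $j$.

We also divide the circle into *cells* $\mathfrak c$ of length $|\mathfrak c|=2\pi M^{-J}$. Each cell has a *base point* $(\pi T,\mathbf k_{\mathfrak c})$, where $\mathbf k_{\mathfrak c}$ is a lattice momentum closest to the point of $F$ at its centre. The base point of the cell containing $p$ is denoted $\hat p$.

### Norms

For $y_1,\dots,y_m\in\mathbb R\times\mathbb Z^2$, let $\delta_0$ and $\delta_1$ be the temporal and spatial diameters of $\{0,y_1,\dots,y_m\}$. Put
$$w_j=(1+M^{-j}\delta_0)^2(1+M^{-j}\delta_1)^{1/2}.$$
For a function $\Phi$ on a set of $m$–tuples of momenta, let $\|\Phi\|_j$ be the infimum of $\int w_j\,d|\mu|$ over all measures with $\Phi=\int e^{i\sum k_b\cdot y_b}d\mu$ on that set. This is an algebra norm. It decreases when the set shrinks or $j$ increases.

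**Lemma II.2.** *Let $M^{-j}\le\rho\le CM^{-i}$. Suppose that one variable of $\Phi$ stays within $\rho$ of $k_*$, and let $\Phi_*$ be $\Phi$ with that variable frozen at $k_*$. Then*
$$\|\Phi-\Phi_*\|_j\le C(\rho M^i)^{1/2}\|\Phi\|_i,$$
*where the last norm is taken on any set containing the arguments of both functions.*

**Proof.** Multiply $e^{i(k-k_*)\cdot y}-1$ by a smooth cutoff to $|k-k_*|\le2\rho$. It remains to note that, with $\delta=\max(\delta_0,\delta_1)$,
$$\min(1,\rho\delta)\,w_j\le C(\rho M^i)^{1/2}w_i.\qquad∎$$

Let $W^{(n)}$ be an antisymmetric, translation invariant kernel with $n$ legs, half incoming and half outgoing. Regard it as a function of $n-1$ signed momenta. Let $|W^{(n)}|_s$ be its norm on the tuple $s$, summed over spins.

For $p\in\{1,3,5\}$ with $p<n$, let $\|W^{(n)}\|_{[p]}$ be the sum of $|W^{(n)}|_s$ over all labels but $p$, maximized over the remaining legs and their labels. Set
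$$\|W^{(n)}\|=\max_p\varepsilon_j^{-(p-1)/2}\|W^{(n)}\|_{[p]},\qquad N_j(W)=\sum_{n\ge2}(4h)^nM^j\gamma_j^{n-2}\|W^{(n)}\|.$$
Here $h$ is a large constant depending on $M$. Define $N_j'$ in the same way with $2h$ in place of $4h$. The next lemma is proven in §B.

**Lemma II.3.** *For $n\ge4$ we have $N_{j+1}(W^{(n)})\le c^nr^{3-n/2}N_j'(W^{(n)})$. If $n\in\{4,6\}$ and $j\ge2$, the exponent may be replaced by $2-n/2$.*

### The Propagators

Let $\mathcal B$ be the set of sequences $\sigma=(\sigma_0,\dots,\sigma_{J-1})$ of spin independent functions such that $\sigma_j$ is supported in $\{|z|\le M^{-j}\}$ for $j\ge1$, and
$$\|\sigma\|:=\max_{j,s}M^j\varepsilon_j^{-1}\|\zeta_s\sigma_j\|_j\le u.$$
A bar over a function denotes its average over $k_0=\pm\pi T$. Put
$$\Sigma=\sum_j\sigma_j,\qquad G=(z+\Sigma-\bar\Sigma)^{-1},\qquad D_t=\chi_tG.$$
On each cell define $Z$ by
$$Z^{-1}=1+\frac{\Sigma(-\pi T,\mathbf k_{\mathfrak c})-\Sigma(\pi T,\mathbf k_{\mathfrak c})}{2\pi iT}.$$

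**Lemma II.4.** *Let $\sigma\in\mathcal B$ and $t\in[j,j+1]$, with $t=1$ if $j=0$.*

*a) $\|\zeta_s(D_j-D_t)\|_j\le CM^j$ and, for $j\ge1$, $\|\zeta_s\dot D_t\|_j\le CM^j$.*

*b) Let $\mathcal C$ be $D_j$, $D_t$ or their difference. Any determinant of entries $\langle e_b,e_{b'}\rangle\,(\zeta_{s_b}\mathcal C\zeta_{s_{b'}})(y_b-y_{b'})$, with vectors of length at most one, is bounded by $C\gamma_j$ per row and column.*

*c) $|Z-1|\le Cu$, $\ |Z(\mathbf k)-Z(\mathbf k')|\le Cu(|\mathbf k-\mathbf k'|+T)^\kappa$ and, for small $|z|$,*
$$G^{-1}=e-ik_0/Z+O(u|z|^{1+\kappa}).$$

This is proven in §A.

### The Recursion

Let $\mathcal V$ be the quartic Grassmann interaction. Wick ordering it with respect to $G$ produces an instantaneous, finite range term $\Sigma_{HF}$. With
$$\delta e=-\bar\Sigma-g\Sigma_{HF},\tag{II.1}$$
the action of $H$ is, up to a constant,
$$\int\bar\psi G^{-1}\psi\ +\ :g\mathcal V-\int\bar\psi\Sigma\psi:_G .$$

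At step $j$, the terms $\sigma_i$ with $i\ge j+2$ vanish on the support of the covariance being integrated. They can be carried along unchanged. So we start from $W_0=g\mathcal V-\int\bar\psi(\sigma_0+\sigma_1)\psi$ and, discarding constants, define
$$e^{-:W_t:_{D_t}(\psi)}=\int e^{-:W_j:_{D_j}(\psi+\xi)}\,d\mu_{D_j-D_t}(\xi).$$
Let $\sigma_j'$ be $\chi_j$ times the change of the two–legged kernel during this step. Before the next step, restrict all legs to $\mathcal N_{j+1}$ and *replace* the two–legged kernel by $-\sigma_{j+1}-\sigma_{j+2}$. If $\sigma'=\sigma$, this replacement only reinstates a term that was carried along, and the recursion computes the true effective interaction.

The first step is defined by the series in the next proof. Later steps involve finitely many momenta. For them, differentiation gives
$$\dot W=\tfrac12\,\Delta^{12}_{\dot D}\,e^{\Delta^{12}_D}\,W\otimes W,\tag{II.2}$$
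where $\Delta^{12}_D$ joins the two copies of $W$ by a line $D$.

**Lemma II.5.** *Suppose that $N=N_j(W_j)$ is small.*

*a) $W_t$ is analytic in $W_j$, and $N_j'(W_t-W_j)\le CN^2$.*

*b) For $j\ge1$, the two– and four–legged terms of (II.2) with three or more lines have total norm $N_j\le C\varepsilon_jN^2$.*

**Proof.** Consider two nonnegative functions of sector labels. Identify $\ell$ of their labels, with $\ell$ odd, and sum over these. Fix an odd number $p$ of the remaining labels. An odd number $p_1$ of them sit on one factor, and $p_2=p-p_1$ on the other. Summing first over the labels of the second factor gives
$$\|\Phi\circ_\ell\Phi'\|_{[p]}\le\|\Phi\|_{[p_1]}\|\Phi'\|_{[p_2+\ell]}.\tag{II.3}$$
Hence $\|\cdot\|$ is submultiplicative for $\ell=1$. It gains a factor $\varepsilon_j$ for $\ell=3$ and $p\le3$.

a) We use the Brydges–Battle–Federbush formula (see [SW]). It writes the truncated expectation of $m$ monomials as a sum over trees on $m$ vertices. Each tree line is a propagator. The other contracted legs form a determinant as in Lemma II.4b, averaged against a probability measure.

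Insert one partition of unity on each tree line and one on each leg of the determinant. Every kernel is then evaluated only on a tuple of sectors, so it may be replaced by any measure that represents it there. A tree line costs $CM^j$ and a leg of the determinant costs $C\gamma_j$. The weights are submultiplicative along the tree, and the labels are summed by (II.3).

There are $(m-2)!/\prod(d_v-1)!$ trees with degrees $d_v$. There are $n_v!/(n_v-d_v)!$ ways to attach their lines to a vertex with $n_v$ legs. Since $\sum d_v=2(m-1)$, each vertex receives the factor $M^j\gamma_j^{n_v-2}$. The binomial sums over $d_v$, and over the choice of external legs, increase the radius $2h$ by a constant. So do the two changes of Wick ordering, again by Lemma II.4b. For large $h$ the order $m$ term is therefore at most $(CN)^m$. The term $m=1$ is $W_j$.

b) Expand $e^{\Delta^{12}_D}$ to first order, with integral remainder. The remainder displays two lines $D$ besides $\dot D$. Each is diagonal in the sector label and bounded by $C\gamma_j^2$ in position space. Estimate the other lines by the determinant bound, and use (II.3) with $\ell=3$. ∎

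Write $\Gamma_t$ for the four–legged kernel of $W_t$, and assume $N_j(W_j)\le\bar u$. Every two– or four–legged term of (II.2) with at most two lines contains $W^{(2)}$, except for the three one–loop terms built from two copies of $\Gamma_t$. Initially $N_j(W^{(2)})\le Cu\varepsilon_j$. Gronwall's inequality and Lemma II.5 thus give
$$N_j\big(W_t^{(2)}-W_j^{(2)}\big)\le C\bar u^2\varepsilon_j\tag{II.4}$$
and, for $j\ge1$,
$$\dot\Gamma_t=Q^{pp}_t+Q^{ph}_t+Q^{ph\prime}_t+R_t,\qquad|R_t|_s\le C\bar u^2\varepsilon_j^2/\mathfrak l_j=C\bar u^2\mathfrak l_j^{1/2}.\tag{II.5}$$
Set $X_t=\max_s|\Gamma_t|_s$ and $Y_t=\max_s\phi(s)^{1/4}|\Gamma_t|_s$.

**Proposition II.6 (Ladder Bound).** *Let $1\le j<J$. Suppose that $N_i(W_i)\le\bar u$ and $Y_i\le\bar u$ at all earlier scales. Then*
$$|\Gamma_j|_s\le Cu\,(1+|\log\phi(s)|).$$

This is proven in §III.

**Theorem II.7.** *For every $\sigma\in\mathcal B$ and $j<J$ we have $N_j(W_j)\le Cu$ and $Y_j\le Cu$. The map $\sigma\mapsto\sigma'$ has a unique fixed point. It is analytic in $|g|<u$ and is $O(g^2)$. With the counterterm (II.1), and for real $g$, $W_J$ generates the connected Green's functions of $H$, amputated by $G$.*

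**Proof** (assuming Proposition II.6). We use induction on $j$.

By Lemmas II.3 and II.5a, for large $M$ the norm of the part with at least six legs is at least halved at each step $j\ge2$, and then increased by $C\bar u^2$. So it stays below $C\bar u^2\le Cu$.

The norm $N_j(\Gamma_j)$ is at most $C\mathfrak l_j\|\Gamma_j\|_{[1]}+C\mathfrak l_j^{1/4}X_j$. This is at most $Cu$ by Proposition II.6 and Lemma B.2c. The two–legged part has norm at most $Cu$ by construction. Since $Cu\le\bar u$, the induction closes.

By (II.4), $\|\sigma'\|\le C\bar u^2\le u/4$. The map is analytic, so by Cauchy's estimate it is a contraction of the ball of radius $u/4$. It is at least quadratic in $(g,\sigma)$, so its fixed point is $O(g^2)$.

Complex conjugation, combined with $k_0\to-k_0$ and the exchange of incoming and outgoing legs, is a symmetry of the recursion for real $g$. By uniqueness it preserves the fixed point. So $\delta e$ and $Z$ are real.

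Finally, Dyson's expansion and the semigroup property of Gaussian integrals show that the kernels of $W_J$ and the amputated Green's functions have the same Taylor series in $g$. The former are analytic and the latter are meromorphic, so they agree. ∎

## III. Ladders

We assume the hypotheses of Proposition II.6 and take $1\le t\le j$. Once Theorem II.7 is proven, the lemmas below hold for all $t\le J$.

### One–Loop Terms

**Lemma III.1.** *$Y_t\le2\bar u$ and $X_t\le Cu+C\bar u^2t$. Each one–loop term obeys $|Q_t|_s\le C\bar u^2$. Moreover,*
$$|Q_t^{pp}|_s\le C\bar u^2M^{-\kappa t},\qquad|Q_t^{ph}|_s\le C\bar u^2t^2\,(\mathfrak l_{\lfloor t\rfloor}/|\mathbf Q|)^\kappa,$$
*where $\mathbf Q$ is any value taken on $s$ by the transfer momentum of that particle–hole channel.*

**Proof.** Write $\mathfrak l=\mathfrak l_{\lfloor t\rfloor}$. The two internal lines cost $C\mathfrak l$. So $|Q_t|_s\le C\mathfrak l\sum|\Gamma_t|_{s'}|\Gamma_t|_{s''}$, summed over the internal labels.

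By Lemma B.2c, $\sum\phi(s')^{-1/2}\le C/\mathfrak l$ when one label is fixed. Cauchy–Schwarz gives $|Q_t|_s\le CY_t^2$. With (II.5) and continuity in $t$, this proves the first three claims.

For the others, bound both kernels by $X_t$. Lemma B.1 restricts the internal labels to a fraction $C\mathfrak l^\kappa$, respectively $C(\mathfrak l/|\mathbf Q|)^\kappa$, of all sectors. ∎

### The Forward Kernel

Let $K_t(k,k';q)$ be the antisymmetrized amplitude of $\bar\psi_k\psi_{k+q}\bar\psi_{k'+q}\psi_{k'}$ in $\Gamma_t$. It is a matrix in pairs of spins. Separating the channel with transfer $q$, we write (II.5) as
$$\dot K_t=-K_tb_tK_t+E_t,\qquad b_t(p)=\partial_t\big(D_t(p)D_t(p+q)\big).\tag{III.1}$$
Here $(Kb K')(x,y)=\int dp\,K(x,p)b(p)K'(p,y)$.

An index $x$ may be a momentum. When $q=0$, it may also be a sector of scale $j$. In that case $K_t(x,y)$ is a function on that sector, and $|K_t(x,y)|$ means its norm $\|\cdot\|_j$. Put
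$$d(x,y)=\mathfrak l_J+\angle(x,y),\qquad|\!|\!|K|\!|\!|=\sup d(x,y)^{1/4}|K(x,y)|.$$

The integral of $|b_t|$ over a cell is at most $C|\mathfrak c|$. The other particle–hole channel has transfer $\mathbf k-\mathbf k'$. So Lemma III.1 gives
$$\sup|Kb_tK'|\le C|\!|\!|K|\!|\!|\,|\!|\!|K'|\!|\!|,\qquad|\!|\!|K_t|\!|\!|\le C\bar u,\qquad|\!|\!|E_t|\!|\!|\le C\bar u^2M^{-\kappa t}.\tag{III.2}$$
The last two bounds remain true if $|\cdot|$ is replaced by the norm on a tuple of scale $\lfloor t\rfloor$ containing the arguments.

**Lemma III.2.** *Let $q=0$.*

*a) For $p\in\mathcal N_{\lfloor t\rfloor}$, $\quad d(x,p)^{1/4}|K_t(x,p)-K_t(x,\hat p)|\le C\bar uM^{-\kappa t}$.*

*b) $\sup|K_tb_tK_t|\le C\bar u^2(M^{-\kappa t}+TM^t)$.*

**Proof.** a) Fix $t$ and $p$, and put $\delta_\tau(x)=K_\tau(x,p)-K_\tau(x,\hat p)$ for $1\le\tau\le t$. Then
$$\dot\delta_\tau=-K_\tau b_\tau\delta_\tau+E_\tau(\cdot,p)-E_\tau(\cdot,\hat p).$$
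We have $|p-\hat p|\le CM^{-t}$. By Lemma II.2, the weighted norm of the difference of the $E$'s is at most $C\bar u^2M^{(\tau-t)/2}M^{-\kappa\tau}$. That of $\delta_1$ is at most $CuM^{-t/2}$. Gronwall's inequality costs only $e^{C\bar u(t-\tau)}$, which proves (a).

b) By (a), we may replace $p$ by $\hat p$ in both kernels. It then suffices to show that
$$\Big|\int_{\mathfrak c}b_t\,dp\Big|\le C|\mathfrak c|(M^{-\kappa t}+TM^t).$$
On the support of $b_t$, $|z|$ is comparable to $M^{-t}$. Use $k_0$, $e$ and the polar angle as coordinates. Replace $G$ by $(e-ik_0/Z)^{-1}$, freeze the Jacobian on $F$, and replace the frequency sum by an integral. By Lemma II.4c, these changes are within the allowed error.

The cutoff is radial in $(e,k_0)$. So what remains is a multiple of
$$\int_0^{2\pi}\frac{d\vartheta}{(\cos\vartheta-iZ^{-1}\sin\vartheta)^2}=\Big[\frac{\sin\vartheta}{\cos\vartheta-iZ^{-1}\sin\vartheta}\Big]_0^{2\pi}=0.\qquad∎$$

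**Proof of Proposition II.6.** Let $\phi=\phi(s)$ and $\ell=1+|\log\phi|$. If $\phi\le C\mathfrak l_j$, the bound on $X_j$ suffices.

Otherwise integrate (II.5) from $1$ to $j$. The initial value is $O(u)$, and $R_t$ and $Q_t^{pp}$ contribute $O(\bar u^2)$. By Lemma III.1, a particle–hole channel whose transfer is at least $\phi/c$ somewhere on $s$ contributes $O(\bar u^2\ell)$.

By Lemma B.3, at most one channel is left, and its transfer obeys $|q|\le\rho=CM^{-j}/\phi$ throughout $s$. The times $t\ge j-C\ell$ contribute $O(\bar u^2\ell)$. At earlier times we freeze $q$ at zero, which by Lemma II.2 costs $C\bar u^2(\rho M^t)^{1/2}$. Then we apply Lemma III.2b with $x$ and $y$ sectors of $s$. Both bounds have integral $O(\bar u^2)$. ∎

## IV. External Fields

From now on $\sigma$ is the fixed point. The norms of §II only see legs that approach the Fermi curve. We now add legs that are never integrated. They receive a weight that decreases with the scale, so that they need no ladder estimate of their own. Lemma II.5 applies unchanged, since such legs are merely further components of $\psi$ with covariance zero.

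### The Two–Point Function

**Proposition IV.1.** *For complex $|g|<u$ and small $|z|$, $\ S=G\,(1+O(|z|^\kappa))$.*

**Proof.** We have $S=G-G^2W_J^{(2)}$. For $k\in\mathcal N_{J-1}$, (II.4) suffices.

Let $k\in\mathcal N_i\setminus\mathcal N_{i+1}$ with $i<J-1$. At the end of step $i$, $|W^{(2)}(k)|\le CM^{-i}\varepsilon_i$. At each scale $j>i$, keep the fields of momentum $k$. Give them the single label $\{k\}$ and an extra weight $r^{-9(j-i)/8}$ per leg. The term $\bar\psi_k\psi_k$ does not affect the recursion, so omit it from the norm. By conservation of momentum, there is no other quadratic term containing $k$.

The first estimate of Lemma II.3 does not use the position of such a leg. It loses at most $c^nr^{3-n/2}$, and for large $M$ the new weight more than compensates for this. So the terms containing $k$ keep norm $O(u)$.

The proof of (II.4) now gives
$$|\dot W^{(2)}_t(k)|\le CM^{-j}\varepsilon_jr^{9(j-i)/4}=CM^{-i}\varepsilon_i\,r^{-(j-i)/2}.$$
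Summing over $j$ yields $|W_J^{(2)}(k)|\le CM^{-i}\varepsilon_i$. ∎

### Sources as Additional Indices

Given observables $A$ and $B$, introduce two new Grassmann fields. Add to the action
$$\lambda\int dx\,\big(\bar\eta_A\eta_A(x)A(x)+\bar\eta_B\eta_B(x)B(x)\big),$$
with a small constant $\lambda$. The legs $\eta$ are assigned the sectors of §II, but *with no restriction on the frequency*, and an extra weight $r^{-j/16}$ each. Terms quadratic in $\eta$ and free of $\psi$ are omitted.

Lemma II.3 uses only spatial momenta, so it still applies. For $j\ge2$ it loses at most a constant $c$, independent of $M$. Every term containing $\eta$ gains at least $r^{-1/8}$ per step. Hence these terms keep a small norm at all scales.

The effective interaction depends on $\eta$ only through the products $\bar\eta\eta$. Thus a four–legged kernel containing $\eta$ depends on the momenta of such a pair only through their difference $q$. Every small $\mathbf q$ is a chord of $F$, so every small $q$ is available at every scale.

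We divide these kernels by $\lambda$ or $\lambda^2$ and denote them $K_t(A,p;q)$, $K_t(p,B;q)$ and $K_t(A,B;q)$. So $A$ and $B$ become two further indices, which are never summed over. We set $d=1$ if either index is $A$ or $B$. By Dyson's expansion,
$$\Pi_{AB}(q)=-K_J(A,B;q),\tag{IV.1}$$
and $K_J(p,B;q)$ is the three–point function amputated by $G$.

**Lemma IV.2.** *Equation (III.1) holds for the new indices. The new entries of $E_t$ are $O(M^{-\kappa t})$ and those of $K_t$ are $O(e^{C\bar ut})$, in the norm of any tuple. For $q=0$ and $t\le J/2$, Lemma III.2 holds for the new indices, with both right hand sides replaced by $CM^{-\kappa t}$.*

**Proof.** A one–loop term cannot separate a pair $\bar\eta\eta$, so only the forward channel occurs. The remainder is bounded as in (II.5). Removing the weights of at most four legs gives $Cr^{j/4}\mathfrak l_j^{1/2}=C\mathfrak l_j^{1/4}$.

The equation for $K_t(A,\cdot)$ is linear, with a coefficient of size $C\bar u$. The derivative of $K_t(A,B)$ is quadratic in these entries. Gronwall's inequality gives the second bound.

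The proof of Lemma III.2 can now be repeated, with extra factors $e^{C\bar ut}$. They are absorbed by decreasing $\kappa$, because $u$ is small and $TM^t\le CM^{-t}$ for $t\le J/2$. ∎

### Summing the Ladder

We now keep only the spin diagonal indices $(p,\sigma)$. They form a closed system, because $A$ and $B$ conserve the number of particles of each spin. Let $J'=\lfloor J/2\rfloor$ and
$$\Gamma_*(x,y)=K_{J'}(\hat x,\hat y;0),\qquad\hat A=A,\quad\hat B=B,$$
averaged over a simultaneous change of sign of the frequencies $\pi T$. This is a step function of the momentum indices. By (III.2) and Lemmas III.2 and IV.2,
$$|\!|\!|K_t(\cdot,\cdot;0)-\Gamma_*|\!|\!|\le CM^{-\kappa t}\qquad(1\le t\le J').\tag{IV.2}$$
In particular the entries of $\Gamma_*$ with a new index are bounded. Its block of momentum indices has norm $O(\bar u)$.

Now let $g$ be real. Then that block is real and symmetric. For a measure $\mathsf B$ on $\mathcal F$ with bounded density, the ladder
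$$\mathsf L[\mathsf B]=\Gamma_*-\Gamma_*\mathsf B\Gamma_*+\Gamma_*\mathsf B\Gamma_*\mathsf B\Gamma_*-\cdots$$
converges. Let $\alpha$ be the function on $F$ given by Lemma I.1 with $\theta(E,k_0)=\varphi(|E/Z-ik_0|)$. Define
$$\Gamma^\omega=\mathsf L[-Z^2\alpha\nu],\qquad f=Z\Gamma^\omega Z,\qquad a=Z\,\Gamma^\omega(A,\cdot),\qquad b=Z\,\Gamma^\omega(\cdot,B),\qquad c_{AB}=-\Gamma^\omega(A,B).$$

**Theorem IV.3.** *For all small $q$,*
$$-K_J(A,B;q)=c_{AB}+\langle a,\Omega_q(1+f\Omega_q)^{-1}b\rangle+O\big((|q|+T)^\kappa\big).$$
*If $|q|\le2\pi T$, $k=(\pm\pi T,\mathbf k_{\mathfrak c})$ and $k+q\in\mathcal N_{J-1}$, then also*
$$Z\,K_J(k,B;q)=\big((1+f\Omega_q)^{-1}b\big)(\mathbf k)+O(T^\kappa).$$

**Proof.** Let $m\le J$ be the largest integer with $|q|\le M^{-m}$. Put $m'=\lfloor m/2\rfloor$ and $m''=\min(J,\lfloor3m/2\rfloor)$. Call a quantity *negligible* if it is $O(M^{-\kappa m})$.

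*Step 1: times before $m'$.* By Lemma II.2, changing $q$ to $0$ in $K_{m'}$ costs at most $CM^{-m/4}e^{C\bar um}$. With (IV.2), this shows that $K_{m'}(\cdot,\cdot;q)-\Gamma_*$ is negligible.

*Step 2: the bubble.* For $m'\le t\le m''$, let $\mathsf B_t$ be the measure on cells obtained by integrating $b_\tau$ over the cell and over $m'\le\tau\le t$.

Linearize at the point of $F$ with the same polar angle as $p$. That is, freeze $Z$ and the Jacobian, use Lemma II.4c, and replace $e(\mathbf p+\mathbf q)$ by $e(\mathbf p)+\nabla e\cdot\mathbf q$. The last replacement has error
$$O(|q|M^{-\tau}+|q|^2)=O(M^{-\tau}M^{-m/2}).$$
One line of $b_\tau$ has denominator comparable to $M^{-\tau}$. On the other line use
$$|z^{-1}-z'^{-1}|\le2|z-z'|^{1/2}\max(|z|^{-3/2},|z'|^{-3/2}).$$
The right side is integrable in $(k_0,e)$. So the linearization changes the density of $\mathsf B_t$ by a negligible amount.

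In the variable $E=Ze$, the linearized measure is $Z^2(I_{m'}-I_t)\nu$. Here $I_t$ is the bubble of Lemma I.1 with $\Lambda=M^{-t}$ and $\omega=\mathbf v\cdot\mathbf q$. Hence $\mathsf B_t$ has bounded density, and $I_{m'}-(\Omega_q-\alpha)$ is negligible.

If $m''=J$, then $I_{m''}=0$. Otherwise $|q|>M^{-m-1}$, and $I_{m''}$ vanishes unless $|\omega|+|q_0|\le CM^{-m''}$. By Lemma B.1, this confines it to a set of negligible measure. The weight $d^{-1/2}$ has a negligible integral over such a set. Therefore
$$\mathsf L[\mathsf B_{m''}]-\mathsf L[Z^2(\Omega_q-\alpha)\nu]\quad\text{is negligible.}\tag{IV.3}$$

*Step 3: times between $m'$ and $m''$.* The step function $L_t=\mathsf L[\mathsf B_t]$ solves $\dot L=-Lb_tL$, with $L_{m'}=\Gamma_*$. So $\delta=K-L$ obeys
$$\dot\delta=-Kb_t\delta-\delta\,b_tL+E_t.$$
Its initial value and $E_t$ are negligible.

Apply (III.2) and Gronwall's inequality three times: to the block of momentum indices, then to the entries with one new index, and last to the entry $(A,B)$. Each stage loses at most $Cm\,e^{C\bar um}$. So $K_{m''}-L_{m''}$ is negligible.

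*Step 4: times after $m''$.* These occur only if $m''<J$, and then we need only the entry $(A,B)$. The bubble $b_t$ vanishes unless $|q_0|\le2M^{-t}$ and both $\mathbf p$ and $\mathbf p+\mathbf q$ are within $CM^{-t}$ of $F$. By Lemma B.1, $\int|b_t|\,dp\le CM^{-\kappa(t-m)}$. By Lemma IV.2,
$$|\dot K_t(A,B)|\le Ce^{C\bar ut}M^{-\kappa(t-m)}+CM^{-\kappa t}.$$
The integral of this over $t\ge m''$ is negligible.

Finally, the second ladder in (IV.3) is the ladder with rung $\Gamma^\omega$ and bubble $Z^2\Omega_q\nu$. Its entries are the expressions in the theorem. ∎

## V. Conservation Laws and Real Time

### Ward Identities

**Proof of Theorem I.2.** Take $g_0\le u/2$.

The bound on $\delta e$ follows from (II.1) and the estimate of $\bar\sigma_i$ in §A. The functions $Z$ and $\Gamma_*$ are analytic and bounded in $|g|<u$. We have $Z=1+O(g^2)$, and the first order term of $\Gamma_*$ is the bare amplitude at the base points. Cauchy's estimate gives the stated bounds on $Z$ and $f$.

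Part (a) is Proposition IV.1 together with Lemma II.4c. Part (c) is (IV.1) together with Theorem IV.3.

*Part (d).* Let $A=n_{\mathbf 0\sigma}$ and $q=(2\pi T,\mathbf 0)$, so that $\Omega_q=0$. The operator $N_\sigma=\sum_{\mathbf x}A_{\mathbf x}$ commutes with $H$. Hence $\Pi_{AB}(q)=0$, and (c) gives $c_{AB}=O(T^\kappa)$. Also $c_{BA}=c_{AB}$.

In a time ordered product, $N_\sigma(\tau)$ is constant except for unit jumps at the times of $a_\sigma$ and $a^*_\sigma$. Taking Fourier transforms,
$$G(k)G(k+q)\,K_J\big((k,\sigma'),A;q\big)=\delta_{\sigma\sigma'}\,\frac{S(k)-S(k+q)}{-iq_0}.$$
Take $k=(-\pi T,\mathbf k_{\mathfrak c})$. By (a) and Proposition IV.1, $K_J=\delta_{\sigma\sigma'}Z^{-1}+O(T^\kappa)$. The second formula of Theorem IV.3 now gives $a=\delta_{\sigma\sigma'}+O(T^\kappa)$. Both errors can be absorbed in (c).

*Part (b).* Let $B$ be the observable with $\sum_{\mathbf x}B_{\mathbf x}=\partial_gH$. It includes the derivative of the counterterm. By Cauchy's estimate, its coefficients obey the required bound uniformly for $|g|\le g_0$. At $q=0$,
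$$K_J(k,B;0)=(S/G)^2\,\partial_gS^{-1}(k).$$
At a base point, $S^{-1}-z=O(T)$ on the whole disc $|g|<u$. So the right side is $O(T)$. Since $\Omega_0=1$, Theorem IV.3 gives $(1+f)^{-1}b=O(T^\kappa)$. With $A=n_{\mathbf 0\sigma}$, parts (c) and (d) yield
$$\partial_g\langle n_{\mathbf 0\sigma}\rangle=-\Pi_{AB}(0)=-\langle a,(1+f)^{-1}b\rangle+O(T^\kappa)=O(T^\kappa).$$
Integrate from $g=0$, where (b) is elementary. ∎

### The Kinetic Equation

**Proof of Theorem I.3a.** The hopping coefficients of $\delta e$ range over a precompact subset of $\ell^1$. The functions $Z$ are asymptotically equicontinuous. So is $K_t(\hat x,\hat y;0)$ for each fixed $t$, by Lemma II.2.

By (IV.2), we can therefore pass to a sequence along which $\delta e$ and $Z$ converge, and $\angle^{1/4}f$ converges uniformly. We may also assume that the states converge. Letting $T\to0$ in the energy–entropy inequality [BR] shows that the limit is a ground state. Its density is given by Theorem I.2b.

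The iteration that proves the Lieb–Robinson bound [NSY] dominates $\|[n_{\mathbf x}(t),n_{\mathbf 0}]\|$ by $C\sum_m(C|t|)^m\mathsf J^{*m}(\mathbf x)/m!$. Here $\mathsf J\in\ell^1$ majorizes the hopping, the interaction and the unit mass at the origin. This bound is summable, with uniformly small tails. So the finite volume functions $\mathcal R$ converge locally uniformly in $(t,\mathbf q)$.

In finite volume let $\rho_{\mathbf q}=\sum_{\mathbf x}e^{-i\mathbf q\cdot\mathbf x}n_{\mathbf x}$, with $\mathbf q\neq\mathbf 0$. Let $E_i$ and $P_i$ be the energies and Gibbs weights. Define the positive measure
$$\mu_{\mathbf q}=L^{-2}\sum_{i,i'}\frac{P_i-P_{i'}}{E_{i'}-E_i}\,|\langle i|\rho_{\mathbf q}|i'\rangle|^2\,\delta_{E_{i'}-E_i},$$
where the quotient is $\beta P_i$ for equal energies. Then, for $q_0\ne0$,
$$\Pi_{nn}(q)=\int\frac{E\,d\mu_{\mathbf q}}{E-iq_0},\qquad\Pi_{nn}(0,\mathbf q)=\mu_{\mathbf q}(\mathbb R),\qquad\mathcal R=\int(1-e^{-iEt})\,d\mu_{\mathbf q}.$$

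The operator $\mathcal L_{\mathbf q}$ is self-adjoint for the scalar product defined by $1+f$. Let $\mu^{\rm L}$ be its spectral measure in the vector $(1+f)^{-1}1$. Its mass is $\langle1,(1+f)^{-1}1\rangle$. Since $\Omega_q(1+f\Omega_q)^{-1}=(\mathcal L_{\mathbf q}-iq_0)^{-1}\,\mathbf v\cdot\mathbf q$,
$$\langle1,\Omega_q(1+f\Omega_q)^{-1}1\rangle=\int\frac{E\,d\mu^{\rm L}}{E-iq_0}.\tag{V.1}$$

Let $\epsilon\to0$ along any sequence. Choose $T\ll\epsilon$ and $L$ so far along our sequence that the finite volume $\mathcal R$, at a lattice momentum next to $\epsilon\mathbf q$, is within $\epsilon$ of its limit for $|t|\le\epsilon^{-2}$. Rescale $E$ by $\epsilon$ in the corresponding measures.

By Theorem I.2c,d, their masses converge to that of $\mu^{\rm L}$. Their transforms converge to (V.1) for each real $q_0\ne0$. The function (V.1) tends to zero as $q_0\to\infty$, so no mass escapes to infinity. By uniqueness of the Stieltjes transform, the measures converge weakly to $\mu^{\rm L}$. Their Fourier transforms then converge locally uniformly. ∎

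### Zero Sound

**Proof of Theorem I.3b.** We restrict to spin independent functions and show that $\mu^{\rm L}$ has an atom. We may assume $g>0$.

Let $\vartheta\in[-\pi,\pi]$ be the polar angle measured from the maximum of $\nabla e\cdot\mathbf q$. Put $\omega=\mathbf v\cdot\mathbf q$. Since $Z(\vartheta)-Z(0)=O(g^2|\vartheta|^\kappa)$, we have $\max\omega=\omega(0)+o(g^2)$.

Continue (V.1) to $iq_0=\omega(0)+g^2y$, with $y$ in a compact subset of $(0,\infty)$. Then $|\Omega|\le C/(g^2+\vartheta^2)$. The substitution $\vartheta=g\vartheta'$ shows that, as $g\to0$,
$$g\int\Omega\,d\nu\longrightarrow-b_0\,y^{-1/2},\qquad b_0>0.$$

Write $f=f_0+f'$, where $f_0$ is the constant kernel $\frac12g\hat V(\mathbf 0)$. Then
$$|f'|\le Cg(|\vartheta|+|\vartheta'|)+Cg^2\angle^{-1/4}.$$
So $|\Omega|^{1/2}f'|\Omega|^{1/2}$ has Hilbert–Schmidt norm $O(g^{1/2})$. It follows that
$$\Pi'=\langle1,\Omega(1+f'\Omega)^{-1}1\rangle=-g^{-1}\big(b_0y^{-1/2}+o(1)\big).$$

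As $f_0$ has rank one, (V.1) equals $\Pi'/(1+f_0\Pi')$. The denominator is real, and it changes sign near $y^{1/2}=\frac12b_0\hat V(\mathbf 0)$. Hence (V.1) has a pole there. This pole is an atom of $\mu^{\rm L}$ above $\max\omega$. ∎

## Appendix A: Bounds on Propagators

**Proof of Lemma II.4.** a) Let $j\ge1$. The free symbol $\zeta_s(\chi_j-\chi_t)/z$ is $O(M^j)$. It is supported in a box with sides $CM^{-j}$, $CM^{-j}$ and $C\mathfrak l_j$, the last being tangent to $F$. In the box the tangential derivative of $e$ is $O(\mathfrak l_j)$. So each derivative along a side costs the inverse length of that side. Integration by parts gives the bound $CM^j$. The same argument treats $\zeta_s\dot\chi_t/z$, and also $1/z$ on $s^\circ=s\cap\{|z|\ge\frac12M^{-j-1}\}$. For $j=0$, first subtract $(1-ik_0)^{-1}$.

It remains to show that $\|\Sigma-\bar\Sigma\|_j\le CuM^{-j}$ on $s^\circ$. A Neumann series then converts the free propagators into the dressed ones.

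Let $i\le j$, and let $\mu$ represent $\sigma_i$ on a sector of scale $i$ containing $s$. Then
$$\sigma_i-\bar\sigma_i=\int(e^{ik_0y_0}-\cos\pi Ty_0)\,e^{i\mathbf k\cdot\mathbf y}\,d\mu.\tag{A.1}$$
On $|k_0|\le2M^{-j}$, the bracket has norm at most $C\tau(1+\tau)$, where $\tau=M^{-j}|y_0|$. So (A.1) has norm at most $Cu\varepsilon_iM^{-j}$. For $j=0$ this bound is immediate.

Let $i>j$. The function $\sigma_i$ vanishes on $s^\circ$ unless $i=j+1$, and that term has norm at most $Cu\varepsilon_iM^{-j}$. On $s$, the function $\bar\sigma_i$ is a sum of $CM^{(i-j)/2}$ pieces $\zeta_{s'}\bar\sigma_i$. These do not depend on $k_0$, so passing from $w_i$ to $w_j$ costs only $M^{(i-j)/2}$. The total is again $Cu\varepsilon_iM^{-j}$. Now sum over $i$.

b) By the bound just proven, $|G|\le2/|z|$. For $j\ge1$ the claim is Gram's inequality, since $\int\zeta_s\chi_j|G|\,dk\le C\gamma_j^2$.

For $j=0$ we use the theorem of Pedra and Salmhofer [PS] that the time ordered covariance $1/z$ obeys such a bound, uniformly in $T$ and $L$. The functions $G-1/z$ and $D_1$ have bounded $L^1$ norm in momentum space, so Gram's inequality applies to them. By Laplace's expansion, determinant bounds add when covariances are added.

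c) By the two temporal moments in $w_i$, (A.1) equals
$$ik_0\int y_0e^{i\mathbf k\cdot\mathbf y}d\mu+O\big(u\varepsilon_i|k_0|\min(1,M^i|k_0|)\big).$$
The last integral is $O(u\varepsilon_i)$. It is Hölder continuous of order $\frac12$ in $\mathbf k$, with constant $Cu\varepsilon_iM^{i/2}$. The claims follow from
$$\sum_i\varepsilon_i\min\big(1,(M^i\delta)^{1/2}\big)\le C\delta^{3/8}.\qquad∎$$

## Appendix B: Sector Counting

Let $\mathbf k(\vartheta)$ parametrize $F$ by the polar angle.

**Lemma B.1.** *For all $\mathbf Q\neq\mathbf 0$ and all unit vectors $\mathbf n$, each of the functions*
$$e(\mathbf Q-\mathbf k(\vartheta)),\qquad e(\mathbf k(\vartheta)+\mathbf Q)/|\mathbf Q|,\qquad\mathbf n\cdot\nabla e(\mathbf k(\vartheta))$$
*has modulus at most $\delta$ on a set of measure at most $c\delta^\kappa$. For the first function, $\mathbf Q=\mathbf 0$ is allowed.*

**Proof.** The third family consists of the limits of the second as $\mathbf Q\to\mathbf 0$. Together they form a family of analytic functions that is compact in every $C^N$. None vanishes identically, by (H1) and (H2). So, for some $N$, the sum of the moduli of the derivatives of orders $0,\dots,N$ is bounded below. The usual sublevel set estimate gives $\kappa=1/N$. ∎

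**Lemma B.2.** *Let $n\in\{4,6\}$ and $\mathfrak l=\mathfrak l_j$. Consider admissible $n$–tuples with the label of leg 1 fixed.*

*a) Each contains an incoming and an outgoing leg, both different from leg 1, whose angle $\psi$ obeys $\phi(s)\le c(\mathfrak l+\psi)$.*

*b) Fix all labels except those of one incoming and one outgoing leg, and fix $\phi$ and $c'$. The number of completions with $\phi(s)\le\phi\le c'(\mathfrak l+\psi)$ is bounded in terms of $c'$ and $e$.*

*c) For $n=4$, at most $c\phi/\mathfrak l$ tuples have $\phi(s)\le\phi$.*

**Proof.** a) Let $\psi$ be the largest angle between an incoming and an outgoing leg among legs $2,\dots,n$. All these legs lie within $c(\mathfrak l+\psi)$ of one of two points $\mathbf k,\mathbf k'\in F$ with parallel tangents. By conservation of momentum and (H3), leg 1 lies within $c(\mathfrak l+\psi)$ of $\mathbf k+m(\mathbf k'-\mathbf k)$ for some integer $m$. Unless $m\in\{0,1\}$, this point is at a distance at least $1/c$ from $F$.

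b) If $\phi$ is at most a large multiple of $\mathfrak l$, there are only boundedly many possible labels. Otherwise, every sector of the tuple lies in a rectangle with sides $c\mathfrak l$ and $c\phi\mathfrak l$, aligned with the tangent at leg 1.

So, on the product of the two free sectors, $\mathbf k(\vartheta)-\mathbf k(\vartheta')$ lies in a fixed rectangle of area $c\phi\mathfrak l^2$. By strict convexity this map is at most two–to–one off the diagonal. Its Jacobian is at least a constant multiple of $\phi$ on that product. Hence the products of free sectors cover an area $O(\mathfrak l^2)$.

c) Suppose first that $\phi/2\le\phi(s)\le\phi$. Choose the pair in (a). The remaining leg has at most $c\phi/\mathfrak l$ labels, and (b) applies to the pair. Now sum dyadically. ∎

**Lemma B.3.** *Let $s$ be an admissible 4–tuple with $\phi=\phi(s)\ge C\mathfrak l_j$. One of its two particle–hole transfers is at least $\phi/c$ on $s$. The other is either at least $\phi/c$ somewhere on $s$, or at most $CM^{-j}/\phi$ everywhere on $s$.*

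**Proof.** Let $k_1+k_2=k_3+k_4$. If both $\mathbf k_1-\mathbf k_3$ and $\mathbf k_1-\mathbf k_4$ were much smaller than $\phi$, all four legs would be much closer than $\phi$. The transfers vary by only $c\mathfrak l_j$ on $s$. This proves the first claim.

Suppose that $\mathbf Q=\mathbf k_1-\mathbf k_3=\mathbf k_4-\mathbf k_2$ is much smaller than $\phi$. Then $\angle(\mathbf k_1,\mathbf k_2)\ge\phi/2$. Taylor's formula gives
$$|\nabla e(\mathbf k_b)\cdot\mathbf Q|\le c(M^{-j}+|\mathbf Q|^2),\qquad b=1,2.$$
Hence $\phi|\mathbf Q|\le c(M^{-j}+|\mathbf Q|^2)$, and so $|\mathbf Q|\le cM^{-j}/\phi$. Finally, $|q_0|\le4M^{-j}$. ∎

**Proof of Lemma II.3.** The norm on a tuple of scale $j+1$ is at most the norm on its parent tuple. Each sector has at most $cr$ children. All labels but one determine the last, up to $cn$ choices. So $\|\cdot\|_{[p]}$ grows by at most $c^nr^{n-p-1}$.

The factors $M^j\gamma_j^{n-2}$ and $\varepsilon_j^{-(p-1)/2}$ are multiplied by $r^{2-\frac32(n-2)}$ and $r^{\frac38(p-1)}$. The total exponent of $r$ is
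$$3-\tfrac n2-\tfrac58(p-1).$$
This proves the first claim, and also the second for $p\ge3$.

Now let $p=1$ and $n\in\{4,6\}$. Suppose that the parent tuple has $\phi\ge c\mathfrak l_j$, with $c$ large. The pair given by Lemma B.2a then has an angle comparable to $\phi$ in all children. By Lemma B.2b, there are at most $cr^{n-3}$ admissible children with leg 1 fixed.

There are only boundedly many other parent tuples with leg 1 fixed. Each has norm at most $\|W^{(n)}\|_{[3]}\le\varepsilon_j\|W^{(n)}\|$, and has at most $cr^{n-2}$ admissible children with leg 1 fixed. Since $r\varepsilon_j\le1$ for $j\ge2$, one power of $r$ is saved in both cases. ∎

## References

[BGM] G. Benfatto, A. Giuliani, V. Mastropietro, *Fermi liquid behavior in the 2D Hubbard model at low temperatures*, Ann. Henri Poincaré **7** (2006) 809; cond-mat/0507686.

[BNPSS] N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer, *Bosonization of fermionic many-body dynamics*, Ann. Henri Poincaré **23** (2022) 1725.

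[BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer, §5.3.

[DR] M. Disertori, V. Rivasseau, *Interacting Fermi liquid in two dimensions at finite temperature I, II*, Commun. Math. Phys. **215** (2000) 251, 291.

[FKTf] J. Feldman, H. Knörrer, E. Trubowitz, *A two dimensional Fermi liquid, Parts 1–3*, Commun. Math. Phys. **247** (2004).

[FKTl] J. Feldman, H. Knörrer, E. Trubowitz, *Particle–hole ladders*, Commun. Math. Phys. **247** (2004). Theorem numbers refer to the 2002 preprint.

[FKTr] J. Feldman, H. Knörrer, E. Trubowitz, *Convergence of perturbation expansions in fermionic models, Parts 1, 2*, Commun. Math. Phys. **247** (2004).

[FMRT] J. Feldman, J. Magnen, V. Rivasseau, E. Trubowitz, *An infinite volume expansion for many fermion Green's functions*, Helv. Phys. Acta **65** (1992) 679.

[L] L. D. Landau, Sov. Phys. JETP **3** (1957) 920; **5** (1957) 101; **8** (1959) 70.

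[Lu] J. M. Luttinger, Phys. Rev. **119** (1960) 1153.

[NL] P. Nozières, J. M. Luttinger, *Derivation of the Landau theory of Fermi liquids I, II*, Phys. Rev. **127** (1962) 1423, 1431.

[NSY] B. Nachtergaele, R. Sims, A. Young, *Lieb–Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems*, Contemp. Math. **717** (2018).

[O] M. Oshikawa, Phys. Rev. Lett. **84** (2000) 3370.

[PFKT] A. Praz, J. Feldman, H. Knörrer, E. Trubowitz, *A proof of Luttinger's theorem*, Europhys. Lett. **72** (2005) 49.

[PS] W. Pedra, M. Salmhofer, *Determinant bounds and the Matsubara UV problem of many-fermion systems*, Commun. Math. Phys. **282** (2008) 797.

[S] M. Salmhofer, *Continuous renormalization for fermions and Fermi liquid theory*, Commun. Math. Phys. **194** (1998) 249.

[SW] M. Salmhofer, C. Wieczerkowski, *Positivity and convergence in fermionic quantum field theory*, J. Stat. Phys. **99** (2000) 557.

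## Notation

| Symbol | Meaning | Defined in |
|---|---|---|
| $Z,\mathbf v,f,\nu$ | quasiparticle weight, velocity, Landau kernel, density of states | §I, §IV |
| $\Omega_q,\ \Pi_{AB},\ \mathcal R$ | model bubble, Euclidean and real time response | §I |
| $\mathfrak l_j,\ \varepsilon_j,\ \gamma_j$ | sector length, overlap gain, Gram constant | §II |
| $\phi(s),\ \mathfrak c,\ \hat p$ | angular spread, cell, base point | §II |
| $G,\ D_t,\ W_t,\ \Gamma_t$ | dressed and soft propagators, effective interaction, its quartic part | §II |
| $K_t,\ b_t,\ E_t$ | forward kernel, bubble, remainder | (III.1) |
| $\Gamma_*,\ \Gamma^\omega,\ \mathsf L$ | limiting rung, dynamic amplitude, ladder sum | §IV |
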